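\documentclass[11pt,a4paper]{report}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Simple Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Polynomial diameter of the alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
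\maketitle

\chapter{Abstract}

\section{Diameter and growth of permutation groups}

Write $\diam(G)$ for the largest diameter of a connected Cayley graph of a finite group $G$. Babai's conjecture predicts that $\diam(G)\le(\log|G|)^{O(1)}$ when $G$ is simple and non-abelian. It is known for the groups of Lie type of bounded rank. For $\Alt(n)$ it asks for a bound polynomial in $n$, and the best published bound is quasi-polynomial.

\section{The main results}

We prove Babai's conjecture for the alternating groups:
\[\diam(\Alt(n)),\ \diam(\Sym(n))\le n^{C}\]
for an absolute constant $C$. We deduce that every transitive permutation group has diameter polynomial in its degree.

\tableofcontents

\chapter{Introduction}

\section{Background}

Let $S$ generate a finite group $G$. Denote by $\diam(G,S)$ the least $l$ such that every element is a product of at most $l$ elements of $S\cup S^{-1}$, and by $\diam^+(G,S)$ the same number when inverses are not allowed.

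Babai's conjecture \cite{BS92} was proved for $\SL_2(\mathbb F_p)$ by Helfgott \cite{He}, for $\SL_2(\mathbb F_q)$ by Dinai \cite{Di}, and in bounded rank by Breuillard--Green--Tao \cite{BGT} and Pyber--Szab\'o \cite{PS}. These proofs rest on the growth property $|A\cdot A\cdot A|\ge\min\{|A|^{1+\eps},|G|\}$, which fails in the alternating groups.

For permutation groups the problem is older than the conjecture \cite{KMS}. Babai and Seress \cite{BS88} bounded $\diam(\Sym(n))$ by $\exp((1+o(1))\sqrt{n\log n})$, and Helfgott and Seress \cite{HS} lowered this to $\exp(O(\log^4n\log\log n))$. Polynomial bounds were known for almost all pairs of generators \cite{BH}, and when a generator fixes $67\%$ \cite{BBS} or $37\%$ \cite{Bam} of the points. Recently Eberhard, Maini, Sabatini and Tracey \cite{EMST} reduced the problem for all transitive groups to the alternating and the classical groups.

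\section{Main results}

\begin{thm}[See \S\ref{s:concl}]\label{main}
There exists $C>0$ such that the following holds for any $n\ge2$. Let $G$ be $\Alt(n)$ or $\Sym(n)$ and let $S$ generate $G$. Then we have
\[\diam(G,S)\le n^C.\]
\end{thm}

\begin{cor}[See \S\ref{s:concl}]\label{maincor}
There exists $C>0$ such that $\diam^+(G,S)\le n^C$ for any transitive permutation group $G$ of degree $n$ and any generating set $S$.
\end{cor}

The proof uses the classification of finite simple groups. We have not computed $C$.

The difficulty is one of economy. The logarithm of the size of a ball must double about $\log n$ times, so a typical doubling may cost only a constant factor in the radius. Random walks and Schreier's lemma cost a factor $n^{O(1)}$, and so can be nested only a bounded number of times.

We first show that the theorem follows once a ball has $\exp(n^\kappa)$ elements, and that a non-identity element with $n^{0.999}$ fixed points produces such a ball. If neither appears, there is a radius at which both the size of the ball and its degree of transitivity stall. There every set of $n^\gamma$ points has a small pointwise stabilizer. An entropy argument, applied twice, then produces a large set with a large stabilizer, which is a contradiction.

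Several of the ideas have ancestors. Counting conjugates inside a stabilizer and descending on the degree come from \cite{HS}. Passing from size to transitivity goes back to Babai \cite{Ba82} and Pyber \cite{Py}, and Lemma \ref{chain} is an analytic relative of the bounds for Steiner systems in \cite{BW,CST}. Chapter \ref{c:tools} adapts the harmonic approach to Gromov's theorem \cite{Kl,ST,Oz} and the Frobenius proof of Jordan's theorem. Theorem \ref{large} combines Bochert's commutator trick with a threshold argument in the spirit of \cite{Ku}.

\section{Organization of the manuscript}

Chapter \ref{c:prel} fixes notation and quotes the results we need. Chapter \ref{c:tools} treats groups whose elements have small order. Chapter \ref{c:useful} relates size, mixing and fixed points in $\Sym(n)$. Chapter \ref{c:growth} studies balls that grow slowly. Chapter \ref{c:main} proves the main results, and Chapter \ref{c:quest} lists some questions.

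\chapter{Preliminaries}\label{c:prel}

\section{Notations}

Throughout, $n$ is large, $\Om=\{1,\dots,n\}$, and $G$ is $\Alt(n)$ or $\Sym(n)$, acting on the left. We take $S$ minimal, so $|S|\le n^2$. Write $|g|$ for the word length and $B(r)=\{g:|g|\le r\}$. Logarithms are natural, $f\ll g$ means $f=O(g)$, and we omit harmless integer parts.

The set of injective $m$-tuples is $\Om^{(m)}$, and $(n)_m$ is its size. $\Fix$ is the set of fixed points and $\fix$ is their number. For $A\subseteq G$, let $A_X$ consist of the elements of $A$ that fix $X$ pointwise. For a tuple $X$, and for a permutation $u$ with a cycle $\Phi$, we have
\begin{equation}\label{os}
|B(r)X|\cdot|B(r')_X|\le|B(r+r')|,\qquad |C_{B(r)}(u)|\le n\,|B(2r)_\Phi|.
\end{equation}
Let $V(\Sigma)$ be the space of real functions on $\Sigma\subseteq\Om$ with sum zero, and $V=V(\Om)$. Outside Chapter \ref{c:tools}, matrices carry the Hilbert--Schmidt norm, measures carry the operator norm, and functions of a tuple or a set carry the mean square norm.

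To \emph{resample} a random permutation $g$ given data $D$ is to take a copy $g'$ that is conditionally independent of $g$ given $D$. Random choices made independently of $g$ always count as part of the data. If $v=g^{-1}g'$ and $Q=\E[g\mid D]$ in some orthogonal representation, then $\E v=\E\,Q^*Q$, and this operator increases with $D$. If $g$ is uniform on $A$, and $D$ takes at most $N$ values for each such choice, then $\Pr(v=1)\le N/|A|$.

\section{Known results}

\begin{thm}[\cite{BBS}]\label{bbs}
If some $1\ne g\in B(r)$ moves at most $n/4$ points, then $\diam(G,S)\ll rn^8$.
\end{thm}

For a simple group $T$ let $\mu(T)$ be its minimal permutation degree. If $T$ is a section of $\Sym(n)$ then $\mu(T)\le n$.

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.5, Theorem 1.8]{EMST}}]\label{emst}
Let $\Gamma$ be a finite group and $\theta,D\ge1$. Suppose $\diam(T)\le\min\{\mu(T)^\theta,D\}$ for every non-abelian composition factor $T$. Let $e(\Gamma)$ be the largest exponent of $N/[N,N]$ for $N\trianglelefteq\Gamma$. Then
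\[\diam(\Gamma)\ll e(\Gamma)\,D\,(\log|\Gamma|)^{31+5\theta}.\]
If $\Gamma$ is transitive of degree $n$, then $\diam(\Gamma)\ll n^{32+7\theta}$. If it is primitive, then the product of the orders of its abelian composition factors is less than $n^5$.
\end{thm}

\begin{thm}[\cite{Ma}]\label{maroti}
A primitive group of large degree $d$ either has order less than $d^{1+\log_2d}$, or lies between $\Alt(a)^b$ and $\Sym(a)\wr\Sym(b)$ acting on $b$-tuples of $c$-subsets of an $a$-set.
\end{thm}

\begin{thm}[{\cite[Theorem 1]{Gi}}]\label{gilmer}
Let $M,M'$ be independent copies of a random subset of a finite set, containing each point with probability at most $0.01$. Then their entropies satisfy $\HH(M\cup M')\ge1.26\,\HH(M)$.
\end{thm}

We also use the fact that a $6$-transitive group contains the alternating group.

\section{Mixing on tuples}

\begin{defn}
A probability measure on $\Sym(n)$ is \emph{$T$-uniform} if it sends every tuple in $\Om^{(T)}$ to a uniform one. We call $B(r)$ \emph{$T$-mixing} if it carries a probability measure of norm at most $n^{-20T}$ on the zero-sum functions on $\Om^{(T)}$.
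\end{defn}

An irreducible representation has \emph{level} $m$ if it first occurs in $\ell^2(\Om^{(m)})$. Its dimension is then at least $\binom{n-m}{m}$. The level $m$ part of $\ell^2(\Om^{(m)})$ consists of the functions that sum to zero in each coordinate.

\begin{fact}\label{basic}
\begin{enumerate}
\item A measure witnessing $T$-mixing is within $n^{-10T}$, in total variation, of a $T$-uniform measure.
\item If a measure on $B(r)$ has norm at most $1-\delta$ on the zero-sum functions on $\Om^{(T)}$, then $B(O(rT\delta^{-1}\log n))$ is $T$-mixing.
\item Let $L$ be generated by elements of $B(r)$ and act on $n^{O(1)}$ points. Then a lazy random walk of length $rn^{O(1)}$ is within $e^{-n}$ of uniform on each orbit. In particular $B(n^{O_k(1)})$ is $k$-mixing.
\end{enumerate}
\end{fact}

For (1), subtract the projection of the measure to the levels $1,\dots,T$, whose density is at most $n^{-18T}$. Then add $n^{-18T}$ times the uniform measure and normalize. The other two parts are standard. The error in (1) is negligible wherever it occurs, and we identify the two measures.

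Unless stated otherwise, \emph{random conjugates} and \emph{random translates} are taken by independent $k$-uniform elements $h\in B(n^{O(1)})$, with $k$ a large constant. By the $k$-th moment inequality, for fixed $\eps>0$ and with probability $1-n^{-10}$, the size of $h\Phi\cap\Psi$ is within $n^\eps(1+\sqrt M)$ of its mean $M$. The same holds for the number of arcs of a given matching that lie in $h\Phi\times h\Psi$.

Let $\varphi$ be a function from tuples or sets to tensors with $j$ indices in $\Om$. Put $(g\varphi)(X)=g(\varphi(g^{-1}X))$, and let $\bar\varphi$ be the average of $g\varphi$ over $\Sym(n)$.

\begin{fact}\label{johnson}
If $\mu$ is $T$-uniform, then $\mu\varphi-\bar\varphi$ has mean zero given any $T-j$ points of $X$.

Let $\psi$ be a function on $m$-sets with mean zero given any $t$ points. Averaging $\psi$ over the subsets of an $M$-set, $M>m$, multiplies $\|\psi\|^2$ by at most $(m)_t/(M)_t\le(m/M)^t$. Averaging over the supersets of an $M$-set, $M<m$, multiplies it by at most $(M/m)^t$.
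\end{fact}

The first claim is immediate. The second holds because, on level $i$, averaging between $a$-subsets and $b$-subsets of an $N$-set, $a<b$, has squared singular value $(a)_i(N-b)_i/((b)_i(N-a)_i)$.

\chapter{Tools from geometric group theory}\label{c:tools}

\section{Groups with elements of small order}

In this chapter operators carry the operator norm.

\begin{defn}
Let $F$ be free on $k\ge2$ letters. A \emph{local kernel of radius $R$} is a set $\mathcal N\ni1$ of words of length at most $R$, closed under inverses, products and conjugation by letters whenever the result has length at most $R$. Words $x,y$ of length at most $R/2$ are in the same \emph{class}, $[x]=[y]$, if $x^{-1}y\in\mathcal N$.
\end{defn}

The relations of length at most $R$ in any $k$-generated group form a local kernel.

\begin{thm}\label{torsion}
There exists $C>0$ such that the following holds for $d\ge1$ and $R=R(d)=\exp(C(d+\sqrt d\log k))$. Let $\mathcal N$ be a local kernel of radius $R$ with at most $e^{d^2}$ classes. Suppose every word $w$ of length at most $e^{-d}R$ has $w^m\in\mathcal N$ for some $1\le m\le e^d$. Then every class contains a word of length at most $\sqrt R$.
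\end{thm}

\begin{proof}
Suppose not. Suffixes of a shortest word in a class are shortest in their classes, so every length up to $\sqrt R$ is the minimal length of some class. We use induction from $\eps d$ to $d$. Choose a small absolute $\eps$, and then large $L$, $d_0$ and $C$ in this order. For $d\le d_0$ there are too few classes, so let $d>d_0$. Put
\[R_1=R(\eps d),\qquad Q=\lceil10^3ke^dR_1\rceil,\qquad t_0=Q^{3000},\qquad t_*=(2^{Ld}t_0^4)^3.\]
Our choices give $R\ge t_*^3$.

\emph{Step 1: an almost harmonic cocycle.} Extend the partial maps $[x]\mapsto[sx]$ to permutations of the classes, and let $\pi$ be the resulting representation of $F$. Let $s$ be a step of the lazy simple random walk, $P=\E\pi(s)$, and $\delta$ the indicator of $[1]$. Put $e_t=\gen{(1-P)P^t\delta,P^t\delta}$. For $t\le t_*$, the function $P^t\delta$ is at least $e^{-d^2}$ somewhere and vanishes within distance $2t+1$ of that place. So $1\ge e_t\ge e^{-2d^2}/(8k(2t+1))$, and $e_{t+1}\ge(1-t_*^{-0.9})e_t$ for some $t<t_*$. Put $\xi=P^t\delta/\sqrt{2e_t}$, $b(w)=\pi(w)\xi-\xi$ and $\bar b=\E b(s)$. Then
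\[\E\|b(s)\|^2=1,\qquad\|b(s)\|^2\le4k,\qquad\|\bar b\|^2\le t_*^{-0.9},\]
and $b(w)$ depends only on $[w]$ when $|w|\le R/8$.

\emph{Step 2: the covariance has a large eigenvalue.} Put $\mathcal MY=\E\,\pi(s)Y\pi(s)^{-1}$ and
\[\Sigma_0=\E\,b(s)\otimes b(s),\qquad\Sigma=t_0^{-1}\sum_{i\ge0}(1-1/t_0)^i\mathcal M^i\Sigma_0,\qquad\lambda=\|\Sigma\|.\]
Let $X_t=s_1\cdots s_t$ be the walk. For some $t=2^it_0^4$ with $i<Ld$, the mutual information of $(s_1,\dots,s_t)$ and $[X_{2t}]$, which is $\HH([X_{2t}])-\HH([X_t])$, is at most $d/L$.

For $j\le2t$ the martingale $M_j=\sum_{i\le j}\pi(X_{i-1})(b(s_i)-\bar b)$ is within $1$ of $b(X_j)$, and $\E\|M_j\|^4\le20t^2$. Let $z=b(X_{2t})/\sqrt t$ if this has norm at most $100$, and $z=0$ otherwise. Then $\E\gen{M_t,z}\ge\sqrt t/2$.

Over $t_0$ steps the martingale moves by at most $4\sqrt k\,t_0$, with conditional covariance at most $4t_0\lambda$. So for $D=4d/L$ and any \emph{fixed} value of $z$ we have $\log\E\exp(D\gen{M_t,z}/\sqrt t)\ll D^2\lambda$. The Donsker--Varadhan inequality gives $d/L\ge D/2-O(D^2\lambda)$. Hence $\lambda\gg L/d$.

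\emph{Step 3: an affine action.} Since $\tr\Sigma=1$, its spectrum has a gap of length $\lambda^2/8$ inside $[\lambda/2,\lambda]$. Let $\Pi$ project to the part $W$ above the gap, so $\dim W\ll d/L$. We have $\Sigma_0-\Sigma=(t_0-1)(\Sigma-\mathcal M\Sigma)$, so
\[1\ge\tr\Pi(\Sigma_0-\Sigma)\ge(t_0-1)\frac{\lambda^2}{16}\,\E\|\pi(s)\Pi\pi(s)^{-1}-\Pi\|^2.\]
Thus $\E\|\Pi b(s)\|^2\ge\lambda$, and each letter commutes with $\Pi$ up to $Q^{-1400}$.

For each free generator $s$ let $\rho(s)$ be the orthogonal map of $W$ nearest to $\Pi\pi(s)\Pi$, and put $\alpha(s)x=\rho(s)x+\Pi b(s)$. Extend $\rho$ and $\alpha$ to $F$. For $|w|\le Q^{40}$, both $\rho(w)-\pi(w)|_W$ and $\alpha(w)0-\Pi b(w)$ have norm at most $Q^{-1000}$. If also $w\in\mathcal N$, then $\pi(w)$ fixes $\pi(x)\xi$ for $|x|\le R/8$. So $b(w)=0$, and $\pi(w)$ is the identity on $W$ up to an error exponentially small in $R/t_0$.

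Call $w$ \emph{null} if $|w|\le Q^{30}$ and $\|\rho(w)-1\|\le Q^{-2}$. Under the first $e^d$ powers of a null word, $\|\rho-1\|$ and $\|\alpha0\|$ grow linearly, and one of these powers is in $\mathcal N$. So for a null word both are at most $Q^{-900}$. Because of this gap we may compute modulo null words, up to length $Q^{20}$, as in a group. There are at most $e^{d^2}$ residues, each of order at most $e^d$.

\emph{Step 4: words near the identity commute.} Call $w$ \emph{small} if $\|\rho(w)-1\|\le1/100$. Let $a,b_0$ be small of length at most $Q^2$, and $b_{i+1}=a^{-1}b_i^{-1}ab_i$. The distance of $\rho(b_i)$ from $1$ shrinks by a factor $50$ at each step, so some $b_i$ of length at most $Q^3$ is null.

Suppose $b_{i+2}$ is null, so $a$ commutes with $b_i^{-1}ab_i$. Let $m$ be the order of $a$ and $\zeta^m=1$. The operator $p=m^{-1}\sum_{j<m}\zeta^{-j}\rho(a)^j$ and its conjugate $p'$ by $\rho(b_i)$ are commuting projections up to $Q^{-800}$. So $(p-p')^3=p-p'+O(Q^{-800})$. As $\|p-p'\|\le1/50$, we get $\|p-p'\|\ll Q^{-800}$. Hence $b_{i+1}$ is null. Going down, $b_1$ is null.

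So the small words of length at most $r\le Q$ generate an abelian group $A_r$ of residues. Adjoining them one at a time shows that $2d^2$ of them suffice, and all its elements have length at most $Q^4$. For some $R_1\le r\le R_1+4d^2$ we have $A_r=A_{r+2}$, and then the letters normalize $A_r$.

The words of length at most $R_1$ with residue in $A_r$ form a local kernel $\mathcal N'$, which contains the small ones. By volume it has $e^{O(\dim^2W)}\le e^{(\eps d)^2}$ classes. By Dirichlet's theorem every word has a small power with exponent $e^{O(\dim W)}\le e^{\eps d}$. By induction its classes have representatives $\tau$ of length at most $\sqrt{R_1}$. Write $s\tau=\tau_sw_{s,\tau}$ with $w_{s,\tau}\in\mathcal N'$. The map $\tau\mapsto\tau_s$ is a permutation.

\emph{Step 5: an almost fixed point.} By Carath\'eodory's theorem, the quadratic function $x\mapsto\E_{s,\tau}\|\alpha(w_{s,\tau})x-x\|^2$ is a convex combination of the terms given by $q\le(\dim W+2)^2$ words $w_1,\dots,w_q$. Let $x$ be the average of $\alpha(w_1^{j_1}\cdots w_q^{j_q})0$, with $j_i$ running modulo the order of $w_i$. Each $w_i$ moves $x$ by at most $Q^{-900}$. So $y=\avg_\tau\alpha(\tau)x$ satisfies $\|y\|\le Q^7$ and $\E\|\alpha(s)y-y\|^2\le Q^{-1800}$. Therefore
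\[\E\|\pi(s)y+b(s)-y\|^2\le\E\|(1-\Pi)b(s)\|^2+Q^{-100}\le1-\lambda+Q^{-100}.\]
But the left side equals $1+\E\|\pi(s)y-y\|^2-4\gen{\bar b,y}\ge1-Q^{-100}$. This contradicts $\lambda\ge1/Q$.
\end{proof}

\begin{cor}\label{lie}
A non-abelian finite simple group $T$ that is not alternating has $\diam(T)\le\mu(T)^{O(1)}$.
\end{cor}

\begin{proof}
We may assume that $T$ has Lie type, of rank $r$ over $\mathbb F_q$. Then $|T|\le q^{O(r^2)}$, its elements have order $q^{O(r)}$, and $\log\mu(T)\gg r\log q$. A minimal generating set has at most $\log_2|T|$ elements. Apply the theorem with $d=O(r\log q)$.
\end{proof}

\chapter{Useful properties of $\Sym(n)$}\label{c:useful}

In this chapter and the next we assume that \emph{every non-identity element of the balls in question moves more than $n/4$ points}. By Theorem \ref{bbs}, Propositions \ref{logmix}, \ref{dense}, \ref{order} and Corollary \ref{finish} then hold without this assumption.

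\section{From size to mixing}

\begin{lem}\label{vectors}
Let $m\le n^{1/20}$. Let $\nu$ be a symmetric probability measure whose second eigenvalue on $\Om^{(m)}$ exceeds $1-\delta^4$. Then there is $f:\Om^{(m)}\to V$ with
\[\|f_X\|\le1,\qquad\|f\|^2\gg m^{-3},\qquad\E_X\sum_{x\in X}f_X(x)^2\ll\frac mn,\qquad\E_{g\sim\nu}\|gf-f\|^2\ll\delta^2.\]
\end{lem}

\begin{proof}
Cheeger's inequality gives $\mathcal X\subseteq\Om^{(m)}$ of density at most $1/2$ with $\E|g\mathcal X\triangle\mathcal X|\ll\delta^2|\mathcal X|$. Let $w_i$ be the density of the first $i$ coordinates of a uniform element of $\mathcal X$, relative to the uniform measure. For $X\in\Om^{(i)}$ and $p\notin X$ put $F_X(p)=(w_{i+1}(X,p)/(n-i))^{1/2}$. Then $\|F_X\|^2=w_i(X)$ and $\E\|gF-F\|^2\ll\delta^2$. Obtain $f_X$ by projecting $F_X$ to $V(\Om\setminus X)$ and then to the unit ball. Both maps are equivariant contractions.

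Since $w_0=1$, and $w_m\ge2$ on $\mathcal X$, we can choose $i$ so that a proportion $1/m$ of $\mathcal X$ has $w_i\le2$ and $w_{i+1}\ge2^{1/m}w_i$. If $w_i(X)\le2$ and the points $p$ with this ratio carry a share $\pi$ of $\|F_X\|^2$, then $\|f_X\|^2\gg\pi w_i(X)/m^2$. So $\|f\|^2\gg m^{-3}$. View $f$ as a function of $m$ coordinates.
\end{proof}

\begin{lem}\label{sizemix}
Suppose $B(r)$ is $T$-mixing, where $100\log n\le T\le m\le n^{1/20}$. Put $M=m+\lceil50m\log n/T\rceil$. If $|B(r)|>2n^M$, then $B(rm^{O(1)})$ is $m$-mixing.
\end{lem}

\begin{proof}
Let $\nu$ be the symmetrized average of the mixing measure $\mu$ and the uniform measure on $B(r)$. If the claim fails, Lemma \ref{vectors} applies with $\delta=m^{-4}$. Put $a=\|f\|^2$.

Take a random $M$-set $Z$, resample a uniform $g\in B(r)$ given $g|_Z$, and put $v=g^{-1}g'$. Let $\Sigma_Z=\avg_{X\subseteq Z}f_X\otimes f_X$. Since $gX=g'X$ for these tuples, $\E\tr(v\Sigma_Z)=a-O(\delta^2)$.

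In mean trace norm, $f\otimes f$ is within $O(\delta)$ of $\mu(f\otimes f)$, and $\overline{f\otimes f}$ is within $O(m/\sqrt n)$ of $(a/n)I$. As $(m/M)^{T-2}\le n^{-20}$, Fact \ref{johnson} shows that $\Sigma_Z$ is within $o(a)$ of $(a/n)I$. So $\E\fix(v)=(1-o(1))n$. Hence $\Pr(v=1)\ge1/2$, and $|B(r)|\le2n^M$.
\end{proof}

For $T$ below $\log n$ a single set $Z$ is not enough, and we need a chain of them.

\begin{lem}\label{chain}
For every $A$ there is $A'$ such that if $|B(r)|\ge n^{A'\log n}$, then $B(rn^{A'})$ is $A\log n$-mixing.
\end{lem}

\begin{proof}
Constants may depend on $A$. We may assume that $r$ exceeds a large power of $n$, so that $B(r)$ is $T$-mixing for a large constant $T$. It suffices to pass from $T$-mixing to $2T$-mixing, for $T\le A\log n$, at the cost of a factor $2^{O(T)}n^{O(1/T)}\log n$ in the radius. Put
\[m=2T,\qquad\eta=2^{-cT}\ge n^{-1/4},\qquad k=\lceil c'\log n/T\rceil,\qquad\delta=8^{-k}\eta,\]
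with $c$ small and $c'$ large. Let $\nu$ be the symmetrized average of the mixing measure $\mu$, the uniform measure on $B(r)$, and the law $\lambda$ of a lazy walk of $n^{O(1)}$ steps. If $\nu$ has spectral gap $\delta^4$ on $\Om^{(m)}$ we are done. Otherwise take $f$ from Lemma \ref{vectors}.

\emph{Step 1: a family of matrices.} Extend $f$ by zero to $\Om^m$. It is within $O(\delta+\sqrt{m/n})$ of a function with mean zero given any $T-1$ coordinates. So some coordinate has influence $\gg\|f\|^2$. Write $f=f_{\alpha,p}$, where $p$ is this coordinate. Subtract the mean over $p$, halve the result, and replace $f$ by $\lambda f$. The conclusions of Lemma \ref{vectors} persist, and now $\sum_pf_{\alpha,p}=0$. Put $a=\|f\|^2\gg T^{-3}$.

If the walk is long enough, $f$ is invariant up to $n^{-100}$ under an $8$-mixing ball. Let $Z$ be a random $2m$-set, called a \emph{pool}, and let $\alpha$ range over the injective $(m-1)$-tuples in $Z$. Then, up to a negligible error, the joint moments of order at most $4$ of the numbers $f_{\alpha,p}(q)$ do not change when a permutation is applied to all the indices $p,q$. We call this \emph{isotropy}.

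Put $Y_{y,z}=\avg_\alpha f_{\alpha,y}\otimes f_{\alpha,z}$. The $\Sym(n)$-average of $f_{\alpha,y}\otimes f_{\alpha,z}$ has squared norm $O(m/n)$. So Fact \ref{johnson} gives
\begin{equation}\label{pool}
\E\|Y_{y,z}\|^2\ll\eta,\qquad\E(\tr Y_{y,z}-a1_{y=z})^2\ll\eta.
\end{equation}
This holds on average over $y=z$ and over $y\ne z$, and hence for every pair by isotropy.

Let $h$ be a function from $\Om$ to a Hilbert space, with sum zero. Use normalized $L^p$ norms, and put $K(h)=\|h\|_4^4/\|h\|_2^4$. A pool turns $h$ into the function $h'(p)=(\sum_qf_{\alpha,p}(q)h(q))_\alpha$, with the mean square norm in $\alpha$. Thus $|h'(p)|^2=\gen{Y_{p,p},Q}$, where $Q$ is the Gram matrix of $h$.

The symmetric square of $V$ is the sum of three irreducibles, of dimensions $1$, $n-1$ and $n(n-3)/2$. The second is spanned by projections of diagonal matrices. So if $\|h\|_2=1$, $Y$ is a symmetric operator on $V$ and $g\in\Sym(n)$ is uniform, Schur's relations give
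\begin{equation}\label{schur}
\E\gen{gYg^{-1},Q}=\tfrac n{n-1}\tr Y,\qquad\operatorname{Var}\gen{gYg^{-1},Q}\ll\|Y\|^2K(h).
\end{equation}
By isotropy, $\E\|h'\|_2^2=(1+o(1))a\|h\|_2^2$ and $\E\|h'\|_4^4\ll(1+\eta K(h))\|h\|_2^4$.

\emph{Step 2: spreading a point.} Start with $h_0=\sqrt n(1_x-1/n)$ for a random point $x$. Apply $k$ independent pools to get $h_1,\dots,h_k$. Call a step $h\to h'$ good if $K(h')\le C_1a^{-2}(1+\eta K(h))$, with $C_1$ a large constant. Splitting according to whether $\|h'\|_2^2\le a\|h\|_2^2/8$, we get $\E[\|h'\|_2^2;\text{good}]\ge a\|h\|_2^2/2$. So
\[\E[\|h_k\|_2^2;\text{ all steps are good}]\gg(a/2)^k.\]
On this event $K(h_k)\ll a^{-2}$, since $K(h_0)\le n$.

\emph{Step 3: separating the points.} Apply each of $k$ further pools to $h=h_k$, getting $\varphi_1,\dots,\varphi_k$. The set $\Om'=\{y:|h(y)|\le10\|h\|_2\}$ has at least $0.99n$ points. Let $y\ne z$ lie in $\Om'$. The coordinates $y,z$ of $f_{\alpha,y}-f_{\alpha,z}$ have mean square $O(1/n)$, so they contribute negligibly. Apply \eqref{pool}, and \eqref{schur} for $\Sym(\Om\setminus\{y,z\})$. If all steps were good, Chebyshev's inequality gives
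\[\Pr\big(|\varphi_i(y)-\varphi_i(z)|^2<a\|h\|_2^2\ \big|\ h\big)\ll\eta a^{-4}\le\sqrt\eta .\]
So with conditional probability at least $1/2$, every such pair is separated in this sense by at least half of the $\varphi_i$.

\emph{Step 4: counting.} Let $g\in B(r)$ be uniform. Run the construction on the $g$-images of $x$ and of the pools, and pull the results back by $g$, getting $\tilde h_i$ and $\tilde\varphi_i$. This amounts to replacing $f$ by $g^{-1}f$. By isotropy the expected Gram matrix of $h_i$ is at most $(2a)^iI$. Hence
\[\E\|\tilde h_{i+1}-h_{i+1}\|_2^2\le4a\,\E\|\tilde h_i-h_i\|_2^2+O(\delta^2(2a)^i),\]
and $\E\|\tilde\varphi_i-\varphi_i\|_2^2\ll\delta^2(4a)^k$.

Let $\mathcal E$ be the event that all pairs are separated as in Step 3 and $\avg_i\|\tilde\varphi_i-\varphi_i\|_2^2\le\delta\|h\|_2^2$, with $h\ne0$. By the choice of $\delta$ we have $\E[\|h\|_2^2;\mathcal E]\gg(a/2)^k$. Always $\|h\|_2^2\le n^k$, so $\Pr(\mathcal E)\ge n^{-2k}$.

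Fix $x$ and the pools so that $\mathcal E$ holds for $n^{-2k}|B(r)|$ elements. If two of them, $g$ and $g'$, agree on $x$ and on the pools, then $v=g^{-1}g'$ satisfies $\avg_{i,y}|\varphi_i(y)-\varphi_i(vy)|^2\le4\delta\|h\|_2^2$. So $v$ fixes $0.9n$ points, and $v=1$. Thus $|B(r)|\le n^{2k+1+4km}=n^{O(\log n)}$, contrary to the hypothesis.
\end{proof}

The next lemma shows that a large set with a large stabilizer improves mixing cheaply.

\begin{lem}\label{boost}
For $0<\gamma,\eps\le10^{-3}$ there is $c>0$ such that the following holds. Suppose $B(r)$ is $T$-mixing, where $1/c\le T\le n^{\gamma/10}$. Suppose a set $\Phi$ of at least $n^\gamma$ points satisfies
\[|B(10r)_\Phi|\ge n^{3\eps T}|B(12r)|/|B(r)|.\]
Then $B(O(rT\log n))$ is $(1+c)T$-mixing. If no non-identity element of $B(2r)$ fixes $n^{0.999}$ points, then so is $B(O_{\gamma,\eps}(r))$.
\end{lem}

\begin{proof}
Put $x=\lfloor\eps T\rfloor$ and $\Delta=\lfloor\gamma x/20\rfloor$, and let $1\le q\le\Delta$. Let $\mu$ be the mixing measure and $\nu$ the uniform measure on $B(r)$. Let $F\in\ell^2(\Om^{(m)})$ have level $m\in(T,T+\Delta]$. View it as a function $Y\mapsto F_Y\in\ell^2(\Om^q)$ of $m-q$ coordinates, of norm $1$, vanishing off the injective tuples.

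Take $h\sim\mu$ and form a tuple $Y=(Y_0,Y_1,Y_2)$ as follows. $Y_0=hP$ for a fixed $(T-2x)$-tuple $P$ in $\Phi$. $Y_2$ is a random injective $x$-tuple in $h(\Phi\setminus P)$. $Y_1$ is a uniform tuple of the remaining length, which is at most $2x$. The law of $Y$ is $\Sym(n)$-invariant, and $Y$ is injective with probability $1-o(1)$.

Resample $g\sim\nu$ given $D=(h,Y_1,g|_{h\Phi\cup Y_1})$. Put $v=g^{-1}g'$ and $Q=\E[g\mid D]$ on $\ell^2(\Om^q)$. The tuple $gY$ is independent of $g$, and it is determined by $D$ and $Y_2$. So Jensen's inequality, used twice, gives
\[(1-o(1))\|\nu\mu F\|^2\le\E\|Q(\mu F)_Y\|^2\le\E\tr(Q^*Q\,\Sigma_Y),\qquad\Sigma=\mu(F\otimes F).\]

Write $\Sigma=\bar\Sigma+\Xi$. For injective $Y$, the matrix $\bar\Sigma_Y$ has trace $1$, commutes with $\Sym(\Om\setminus Y)$, and is supported on level $q$ for that group. So its operator norm is at most $(1+o(1))q!/n^q$. Also $\E\tr Q^*Q=\E\fix(v)^q$.

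Next, $\tr\Sigma_Y\le n^\Delta$, so $\|\Xi_Y\|\le2n^\Delta$. By Fact \ref{johnson}, $\Xi$ sums to zero over any $3\Delta$ coordinates of $Y_2$. The operator $Q$ does not depend on $Y_2$, so we may average $\Xi$ over $Y_2\subseteq h(\Phi\setminus P)$. The second moment of this average involves only $T$ values of $h$, so it is the same as for a uniformly random set. By Fact \ref{johnson}, $\Xi$ contributes at most
\[n^{q/2}\cdot2n^\Delta\big(x/(|\Phi|-T)\big)^{(x-3\Delta)/2}\le n^{-2\Delta}.\]
Therefore $\|\nu\mu F\|^2\le(1+o(1))\,q!\,\E(\fix(v)/n)^q+n^{-\Delta}$.

By \eqref{os}, $B(r)$ has at most $|B(12r)|/|B(10r)_\Phi|$ restrictions to $h\Phi$. So $\Pr(v=1)\le n^{-x}$. With $q=1$ our bound is below $0.8$. With $q=\Delta$ and the extra hypothesis it is below $n^{-\Delta/2000}$. On the levels $1,\dots,T$ the norm of $\nu\mu$ is negligible. Now take convolution powers.
\end{proof}

\section{Subgroups with many fixed points}

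\begin{lem}\label{explore}
Suppose all but $\theta n$ points lie in $L$-orbits of size at least $\lambda+1\ge2$. Take $j\in\{2,3\}$ conjugates of $L$ by independent $4k$-uniform permutations. In the group they generate, the expected proportion of points in orbits of size at most $\Lambda$ is
\[O\big(k\theta+\Lambda k^2/n+\Lambda((j-1)\lambda)^{-k}\big).\]
\end{lem}

\begin{proof}
A walk from a point $x$ makes $k$ steps. In each it picks a conjugate different from the previous one and moves to a random other point of its current orbit. It dies if that orbit has at most $\lambda$ points. Run two independent walks, exposing the conjugating permutations as needed. Each new value is uniform among the unused ones, and accidental coincidences have probability $O(k^2/n)$. Apart from these, a walk dies with probability at most $k\theta$, and two surviving walks end together only if they made the same choices.

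On the other hand, suppose the conjugates are such that the orbit of $x$ has at most $\Lambda$ points and half of the walks survive. Then two walks survive and end together with probability at least $1/(4\Lambda)$.
\end{proof}

\begin{lem}\label{twotrans}
Let $L$ be generated by elements of $B(r)$ and fix $\delta n\ge n^{0.9}$ points. Suppose all but $\theta n\le n/100$ points lie in orbits of size at least $n^{0.7}$. Then $L$ lies in a group $H$, generated by elements of $B(r+n^{O(1)})$, which fixes $\gg\delta^4n$ points and is $2$-transitive on an orbit $\Sigma$ with $|\Sigma|\ge(1-\theta)n$. We can make $\Sigma$ contain half of any given set.
\end{lem}

\begin{proof}
Every large orbit of $L$ meets every large orbit of a random conjugate. So the group $L_1$ they generate has an orbit $\Sigma_1$ containing all of them. By Markov's inequality it usually contains half of the given set. Let $H=\gen{L_1,hL_1h^{-1}}$ with $h$ random, and let $\Sigma\supseteq\Sigma_1$ be its large orbit.

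There are at most $n$ orbits of $L_1$ on $\Sigma_1^{(2)}$. Each is a regular digraph, so it contains a matching of $n/4$ arcs, and hence an arc $(x,y)\in h\Fix(L_1)\times h\Sigma_1$. The stabilizer $H_x$ moves $y$ over all of $h\Sigma_1$. So $\Sigma_1^{(2)}$ lies in the unique orbital of $H$ of valency greater than $n/2$. By regularity, every orbit of $H$ on $\Sigma^{(2)}$ meets $\Sigma_1^{(2)}$.
\end{proof}

Fix such $H$, $\Sigma$ and $\theta$. We say that a group $K\ge H$ \emph{controls $T$ points at cost $(\ell,\epsilon)$} if the following holds. For all $x,y\in\Sigma^{(T)}$ there is a random $g\in K\cap B(\ell)$ with $gx=y$, such that for every $z\in\Sigma$ outside $x$ the law of $gz$ is within $\epsilon$ of uniform on $\Om$. By Fact \ref{basic}, $H$ controls one point at cost $(rn^{O(1)},\theta+2/n)$.

\begin{lem}\label{park}
Let $H\le K_1\le K_2$, where $K_i$ controls $T_i$ points at cost $(\ell_i,\epsilon_i)$. Suppose some $b\in K_2\cap B(\ell_2)$ maps $T_2$ points of $\Sigma$ into $\Fix(K_1)$, and $\epsilon=\epsilon_2+\theta\le1/(2T_1)$. Then $K_2$ controls $T_1+T_2$ points at cost
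\[\big(\ell_1+4\ell_2,\ \epsilon_1+\epsilon/(1-T_1\epsilon)\big).\]
\end{lem}

\begin{proof}
Write $x=(x',x'')$ and $y=(y',y'')$ with $|x'|=|y'|=T_2$. Using the control of $K_2$ and then $b$, choose a random $g_1$ that takes $x'$ to a fixed tuple in $\Fix(K_1)$. Condition on $g_1x''\subseteq\Sigma$, which has probability at least $1-T_1\epsilon$. Choose $g_2$ in the same way for $y$. Let $g_3\in K_1$ be a random element taking $g_1x''$ to $g_2y''$, and put $g=g_2^{-1}g_3g_1$. Then $gx=y$. Given $g_1,g_2$ with $g_1z\in\Sigma$, the law of $gz$ is within $\epsilon_1$ of uniform.
\end{proof}

\section{Corollaries}

\begin{prop}\label{logmix}
For every $A$, the ball $B(n^{O_A(1)})$ is $A\log n$-mixing.
\end{prop}

\begin{proof}
By Lemma \ref{chain} it suffices to prove, for every $A$, that $|B(R)|\ge n^{A\log n}$ when $R$ is a large power of $n$. Suppose not.

Adding a $6$-uniform generator to a group shrinks the expected number of its orbits on $\Om^{(6)}$, minus one, by a constant factor. So $O(\log n)$ elements of length $n^{O(1)}$ generate $\Alt(n)$ or $\Sym(n)$. Theorem \ref{torsion} with $d=O_A(\log n)$ now gives an element $c$ of length $n^{O_A(1)}$ and order greater than $n^2$.

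For some $l$, at least $\sqrt n$ points lie in cycles of $c$ of length $l$. Put $u=c^l$ and $\delta=\fix(u)/n$, and let $\delta_0$ be a small constant. As long as $\delta<\delta_0$ and some $u^i$ with $i\le1/\delta$ fixes $\sqrt\delta\,n$ points, replace $u$ by $u^i$. The total exponent stays at most $n^2$, so $u\ne1$.

If we end with $\delta<\delta_0$, put $\lambda=\delta^{-1/4}$ and $L=\gen u$. Otherwise put $\lambda=\delta_0^{-1/4}$, and let $L$ be generated by a large constant number of random conjugates of $u$. In both cases all but $n/\lambda$ points lie in $L$-orbits of size greater than $\lambda$, and $L$ fixes at least $\lambda^{-O(1)}n$ points. Let $\gamma$ be a small constant.

\emph{Case 1: $\lambda\le n^\gamma$.} In one round, apply Lemma \ref{explore} with $j=3$ and $k=100$, and then adjoin a random conjugate of the resulting group. The second operation squares the proportion of points in small orbits, up to a constant. After $i$ rounds the orbits have size at least $\min\{\lambda^{50^i},n^{0.7}\}$ outside a proportion $\theta=\max\{\lambda^{-1.5^i},n^{-0.1}\}$, and the proportion of fixed points is at least $\lambda^{-O(7^i)}$. When the size first reaches $n^{0.7}$, we have $\theta\le(\log n)^{-3}$ and at least $n^{1-O(\sqrt\gamma)}$ fixed points.

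Take $H$ from Lemma \ref{twotrans}, and apply Lemma \ref{park} $2A\log n$ times with $K_1=H$, $T_1=1$ and $K_2=G$. A ball of radius $n^{O_A(1)}$ then joins any two $2A\log n$-tuples of $\Sigma$, so it is too large.

\emph{Case 2: $\lambda>n^\gamma$.} Now $u$ has a cycle $\Phi$ of length greater than $n^\gamma$. Let $T(r)\le2A\log n$ be the largest $T$ for which $B(r)$ is $T$-mixing. Consider the radii $r=12^ir_0$, where $r_0\ge|u|$ and $T(r_0)$ is at least a large constant. At most $A\log n$ of them have $|B(12r)|>n|B(r)|$, and $O((\log\log n)^2)$ of them satisfy the conclusion of Lemma \ref{boost} with $T=T(r)$ and $\eps=10^{-3}$. Take any other $r$.

Then $|B(10r)_\Phi|\le n^{1+3T/1000}$. By \eqref{os}, $u$ has at least $|B(r)|n^{-2-3T/1000}$ conjugates in $B(3r)$, and each fixes at least $n^{0.4T}$ tuples of $\Om^{(T)}$. But \eqref{os} also gives $\sum_{X\in\Om^{(T)}}|B(3r)_X|\le|B(4r)|\le n|B(r)|$, a contradiction.
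\end{proof}

\begin{prop}\label{dense}
There exists $\kappa_0>0$ such that if $1\ne u\in B(r)$ fixes $n^{0.999}$ points, then $|B(rn^{O(1)})|\ge\exp(n^{\kappa_0})$.
\end{prop}

\begin{proof}
Put $\eta=10^{-3}$ and $\delta=\fix(u)/n\le3/4$. A product of $t$ random conjugates of $u$ has at most $\delta^tn+1$ fixed points on average, and its factors have about $\delta^tn$ in common. So we may assume $n^{-\eta}\ll\delta\ll n^{-\eta/2}$.

Proposition \ref{logmix} lets us apply Lemma \ref{explore} to $\gen u$ with $\lambda=1$, $j=3$ and $k=\log_2n$. Rename one of the three conjugates $u$. Lemma \ref{twotrans} gives $H\ni u$ with $\theta\le n^{-\eta/3}$ and $\fix(H)\ge n^{1-13\eta}$, such that $E=\Fix(u)\cap\Sigma$ has at least $\delta n/2$ points.

Suppose $B(\ell)$ is $k$-mixing, where $\ell\ge rn^{O(1)}$ and $100\log n\le k\le n^{\kappa_0}$. Take $h$ from its mixing measure, put $J=\lfloor\log_2k\rfloor-1$, and define
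\[b_0=h,\qquad b_{j+1}=b_jub_j^{-1},\qquad K_j=\gen{H,b_j}.\]
Then $K_0\ge K_1\ge\dots\ge K_J\ge H$, and $K_{j+1}$ fixes $\Fix(H)\cap b_jE$ pointwise.

The word $b_j$ has $2^j$ letters $h^{\pm1}$, separated by letters $u^{\pm1}$. Count the points of $E$ whose trajectory avoids $\Fix(u)$ at each letter $u^{\pm1}$ and ends in $\Fix(H)$. Along one or two such trajectories each value of $h^{\pm1}$ is new, outside an event of probability $O(k^2/n)$. So the count has mean $M\sim|E|\fix(H)/n$ and variance $O(M+nk^2)$. Hence we can fix $h$ with $|\Fix(H)\cap b_jE|\ge\sqrt n$ for all $j<J$.

If $K_{j+1}$ controls $T$ points, then fifteen applications of Lemma \ref{park} with $b=b_j$ show that $K_j$ controls $16T$ points. The costs grow by constant factors. So for small $\kappa_0$, the group $K_0$ controls $16^J\ge(k/4)^4$ points with words of length $\ell k^{O(1)}$. This ball has more than $2n^{2k^2}$ elements. By Lemma \ref{sizemix}, $B(\ell k^{O(1)})$ is $k^2$-mixing.

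Start from Proposition \ref{logmix} and square $k$ until it exceeds $n^{\kappa_0}$. The factors $k^{O(1)}$ multiply to $n^{O(1)}$.
\end{proof}

\begin{prop}\label{order}
Some ball $B(n^{O(1)})$ either contains an element of order greater than $n^{20}$, or contains generators of a group with a quotient $\Alt(d)$ or $\Sym(d)$, where $\log^3n\le d\le n^{0.6}$.
\end{prop}

\begin{proof}
Suppose neither holds up to a large polynomial radius. No ball in this range is $\log^3n$-mixing, since otherwise we could prescribe cycles of all prime lengths up to $40\log n$. By Proposition \ref{logmix} and Lemma \ref{sizemix} we may assume that these balls have at most $\exp(\log^5n)$ elements. Let $f(r)$ be the largest value of $\fix$ on $B(r)\setminus\{1\}$.

\emph{Step 1: $\log f(r)\gg\sqrt{\log n}$ once $B(r)$ is $3\log n$-mixing.} Let $m_1$ be the product of the primes up to $\sqrt{\log n}$. Choose a prime $q\le2\log n$ that does not divide $n-(n\bmod m_1)$. Then $(n\bmod m_1q)\ge m_1$. Take $g\in B(r)$ of order $N$ divisible by $m_1q$. The number of points in cycles shorter than $N$ is congruent to $n$ modulo $m_1q$, so it is at least $m_1$. Each such point is fixed by one of the $O(\log n)$ elements $g^{N/p}$, with $p$ prime.

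Now let $B(\ell)$ be $T$-mixing with measure $\mu$, where $10^8\log n\le T\le\log^3n$. Put $f=f(\ell)$. After multiplying $\ell$ by $\log^{20}n$ at most $O(\log\log n)$ times, we have $f(\ell\log^{20}n)\le f^2$. Put
\[\Delta=\lceil10^{-4}T\log f/\log n\rceil\ge10^4\log f,\qquad m=T+\Delta,\qquad\rho=\ell m^4.\]
We claim that $B(\ell(\log n)^{O(1)})$ is $m$-mixing. Repeating this $O(\sqrt{\log n}\log\log n)$ times gives $\log^3n$-mixing at a total cost $n^{o(1)}$, which is a contradiction. So suppose the claim fails.

\emph{Step 2: $|B(\rho)|\le n^{T+3\Delta}$.} For $f\ge n^{0.1}$ this is Lemma \ref{sizemix}. Otherwise let $\nu(g)$ be proportional to $e^{-|g|/\rho}$. Its mass outside $B(\rho\log^6n)$ is at most $n^{-2}$, so Lemma \ref{vectors} applies with $\delta=m^{-2}$.

For a set $X$, resample $g\sim\nu$ given $g|_X$ and write
\[P_X=\E\,g^{-1}g'=I_X+J_X+R_X.\]
Here $I_X$ projects to the functions on $X$, $J_X$ projects to the constants on $\Om\setminus X$, and $0\le R_X\le1$ acts on $V(\Om\setminus X)$. Let $\tau_k$ be the mean of $\|R_X\|^2$ over $k$-sets. The vectors of Lemma \ref{vectors} are almost fixed by $g^{-1}g'$, so $\tau_m\gg m^{-3}$.

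Suppose $\E\tr P_X\le f^2+1$ for every $k\in[m,m+\Delta]$. Let $U$ average over the $k$-subsets of a $(k+1)$-set. The entries of $J+R$ are non-negative, and an element of $B(\ell)$ changes each by a factor $1+O(m^{-4})$. Also $\|\bar R\|\le n^{-0.2}$. So Fact \ref{johnson} gives
\[\|UR\|\le(1+o(1))\|U\mu R\|+O(m^{-4})\le\sqrt{\tau_k}/5\]
as long as $\tau_k\gg m^{-3}$. For $X'=X\cup\{x\}$ we have $P_{X'}\ge P_X$, so $\gen{R_{X'},R_X}\ge\|R_X\|^2-2R_X(x,x)$. Averaging, $\sqrt{\tau_{k+1}}\,\|UR\|\ge\tau_k/2$. Thus $\tau_{k+1}\ge6\tau_k$, and $\tau_{m+\Delta}>f^2+1$, which is impossible.

So for some $X$ with $|X|\le m+\Delta$ we have $\E\fix(g^{-1}g')>f^2+1$, and hence $\Pr(g=g')\ge1/(2n)$. But $\Pr(g=g')\le n^{|X|}\nu(1)\le3n^{|X|}/|B(\rho)|$. This proves Step 2.

\emph{Step 3: a large centralizer.} By \eqref{os}, $|B(10\ell)_Y|\le f^{T/1000}$ for all $Y\in\Om^{(T)}$. Let $1\ne u\in B(\ell)$ have $f$ fixed points, forming a set $\Phi$, and fix $Y\in\Phi^{(T)}$. There are $(f)_T$ elements $h\in B(\ell)$ with $hY\subseteq\Phi$, and for each of them $h^{-1}uh$ fixes $Y$. So $Z=C_{B(2\ell)}(u)$ has at least $f^{0.998T}$ elements, and every $T$-tuple has at least $f^{0.99T}$ images under $Z$. A tuple made of pairs $(x,ux)$ has at most $n^{T/2+1}$ images, so $f\le n^{0.6}$.

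The group $\gen Z$ preserves $\Phi$. Choose a minimal orbit or block $\Sigma\subseteq\Phi$ with $|\Sigma|\ge T$. The bound on images shows that it exists and that $|\Sigma|\ge f^{0.98}$. Its stabilizer acts primitively on the translates of a maximal sub-block, whose size is less than $T$. This action has degree $d\ge f^{0.97}\ge\log^3n$, and all its orbits on injective $T$-tuples have size at least $d^{0.9T}$.

This excludes the small groups of Theorem \ref{maroti}. The other groups there, apart from $\Alt(d)$ and $\Sym(d)$, preserve a connected graph of valency $bc(a-c)\le d^{0.6}$, and a connected $T$-tuple excludes them. By Schreier's lemma the stabilizer of $\Sigma$ has generators of length $O(n\ell)$. So the second alternative of the proposition holds, contrary to our assumption.
\end{proof}

\chapter{Growth properties of $\Sym(n)$}\label{c:growth}

\section{Entropy in a slowly growing ball}

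From now on entropy $\HH$ and mutual information $\II$ are in base $n$, and $|B(r)|=n^K$. Call $r$ \emph{$\ell$-smooth} if $|B(r+\ell)|\le(1+n^{-10})|B(r)|$. Since $|G|\le n!$, every interval $[r,2r]$ with $r\ge n^{13}\ell$ contains an $\ell$-smooth radius.

Let $r$ be $\ell$-smooth and $|B(2r)|\le n^{(1+\eps)K}$. Take $s,g$ independent and uniform in $B(r)$, and put $z=gs^{-1}$. Then $\II(s;z)=\HH(z)-K\le\eps K$. Take an independent exchangeable sequence of points. Let $X$ consist of its first $m$ terms, and let $y$ be the next one. Put
\[h_m=\HH(sy\mid X,y,s|_X),\qquad h'_m=\HH(sy\mid X,y,s|_X,z).\]
Then $h_m$ is non-increasing, $h_m\ge h'_m$, and by the chain rule
\begin{equation}\label{sum}
\sum_m(h_m-h'_m)\le\eps K.
\end{equation}
Resample $s$ given $(X,s|_X,z)$, and put $v=s^{-1}s'$. Then $g'=zs'$ resamples $g$, and $v=g^{-1}g'$ as well. Replacing $(s,g)$ by $(sa,ga)$ does not change $z$. So by smoothness, the law of $v$ given $X$ is equivariant under conjugation by $B(\ell)$, up to $O(n^{-10})$.

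\begin{lem}\label{couple}
Let $X'$ consist of the first $m'\le m$ points of $X$. Then we have
\[\II(vy;s\mid X',y)\le h_{m'}-h'_m,\qquad h'_m\le\HH(vy\mid X',y)\le2h_{m'}-h'_m.\]
The same holds with all quantities conditioned on a value of $(X',y)$.
\end{lem}

\begin{proof}
Condition on $(X',y)$. Since $s'$ agrees with $s$ on $X'$, we have $\HH(vy\mid s)=\HH(s'y\mid s)\le h_{m'}$. Likewise $\HH(vy\mid g)\le h_{m'}$, while $\HH(vy\mid s,g)\ge h'_m$. As $s$ and $g$ are independent, $\II(vy;s)\le\II(vy;s\mid g)\le h_{m'}-h'_m$. The rest follows.
\end{proof}

\begin{lem}\label{gain}
For every $\xi>0$ there is $\eps>0$ such that the following holds. Let $r$ be $\ell$-smooth, with $K\ge1/\eps$ and $|B(4r)|\le n^{(1+\eps)K}$. Let $u\in B(r)$ fix a set $\Phi$ pointwise, with $|C_{B(2r)}(u)|\le n^{6\eps K}$. Sample the points independently and uniformly from $\Phi$. Then for some $m\le K/50$ we have
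\[\HH(y\mid vy)\le\xi,\qquad h_m\le\HH(vy\mid y)+\xi,\qquad\HH(v)\ge0.9K.\]
\end{lem}

\begin{proof}
First, $\HH(Y\mid sY)\le7\eps K$ for any random tuple $Y$ in $\Phi$ independent of $s$. To see this, let $(Y^*,s^*)$ resample $(Y,s)$ given only $Z=sY$. The element $t=sus^{-1}s^*\in B(4r)$ maps $Y^*$ to $Z$. So
\begin{align*}
(1+\eps)K\ge\HH(t\mid Y^*)&\ge\HH(Z\mid Y)+\HH(sus^{-1}\mid Z)\\
&\ge\HH(Z\mid Y)+\HH(s\mid Z)-6\eps K=K+\HH(Y\mid Z)-6\eps K.
\end{align*}

By \eqref{sum} choose $m\in[K/100,K/50]$ with $h_m-h'_m\ll\eps$. Let $X'$ consist of the first $k=\lfloor\xi m/3\rfloor$ points. The chain rule and the bound just proved give
\[\HH(y\mid s'y,X',s'|_{X'})\le7\eps K/(k+1)\ll\eps/\xi .\]
The left side is at least $\HH(y\mid vy,X',s)$. Dropping $s$ from the condition costs at most $\II(vy;s\mid X',y)\le\II(vy;s\mid X,y)\ll\eps$, by Lemma \ref{couple}. Dropping $X'$ costs at most $\II(vy;X'\mid y)$. This is at most $k/m$, because the points of $X$ are independent and play symmetric roles. So $\HH(y\mid vy)\le\xi$ for small $\eps$.

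The second claim follows from Lemma \ref{couple}. Finally, $\HH(v)\ge\HH(s\mid X,s|_X,z)\ge K-m-\eps K$.
\end{proof}

\section{Growth of large balls}

\begin{thm}\label{large}
For every $\kappa>0$ there is $\eps>0$ such that if $r\ge n^{1/\eps}$ and $|B(r)|\ge\exp(n^\kappa)$, then $|B(20r)|\ge|B(r)|^{1+\eps}$.
\end{thm}

\begin{proof}
Put $\theta=\kappa/2$ and $\beta=\theta^4/10^5$. Choose $\xi$, $\eps'$ and $\eps$ in this order, each very small in terms of the previous constants. Suppose the claim fails. We may assume that $|B(9r)|\le n^{(1+\eps)K}$ and that $r$ is $\ell$-smooth, where $B(\ell)$ is $(100\log n)/\eps'$-mixing. By our standing assumption $K\le0.76n$. Sample the points from $\Om$ without replacement.

\emph{Step 1: for a random set $X$ of any size,}
\begin{equation}\label{sharp}
\HH(s|_X\mid X)\ge\min\{|X|,K\}-2\xi K.
\end{equation}
Let $M$ be the least $m$ such that $\HH(s\mid X,s|_X,z)<\xi K$ or $m\ge1.1K$. Let $\eps'K\le m<M$, and put $m'=m-\eps'K$ and $e=h_{m'}-h'_m$. Then $\Pr(v\ne1)\ge\xi-o(1)$, so $\lambda=\Pr(vy=y)\le1-\xi/5$.

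The function $\Pr(vy=w\mid X,y)$ is invariant under $B(\ell)$ up to $O(n^{-10})$. By Fact \ref{johnson}, for all but a proportion $1/n$ of the pairs $(X',y)$, the law of $vy$ given $(X',y)$ is within $n^{-3}$ of the following one: $y$ has mass $\lambda$, and the rest is uniform outside $X'\cup\{y\}$. Its entropy is $1-\lambda-o(1)$. By Lemma \ref{couple}, for these pairs the conditional value $h(X',y)$ of $h_{m'}$ is at least $\xi/11$. Also $h_{m'}\ge1-\lambda-e-o(1)$.

To bound $\lambda$, fix $(X',y)$. Let $\iota_s$ be $-\log_n$ of the conditional probability of the actual value $sy$ given $s|_{X'}$. Define $\iota_g$ in the same way for $g$, and $\iota$ by conditioning on $(X,s|_X,z)$. The last is the same for $s$ and $g$. Since $\E n^{\iota-\iota_s}\le1$, the positive part of $\iota-\iota_s$ has mean $o(1)$. So, averaging over $(X',y)$ too, both $\E|\iota_s-\iota|$ and $\E|\iota_g-\iota|$ are at most $e+o(1)$.

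Now $\iota_s$ and $\iota_g$ are conditionally independent with mean $h(X',y)$. Hence $\E|\iota-h(X',y)|\le3e+o(1)$, and $\lambda=\E n^{-\iota}\ll e/\xi+o(1)$. Therefore $1-h_{m'}\ll e/\xi+o(1)$.

By \eqref{sum}, the numbers $e$ sum to at most $(\eps+\eps')K$. So $\sum_{m<M}(1-h_m)\le\xi K$. This forces $M<1.1K$, and then $\sum_{m<M}h_m\ge(1-\xi-\eps)K$. This proves \eqref{sharp}.

By \eqref{sharp}, \eqref{os} and Markov's inequality, a random set $X$ with $|X|\ge K$ satisfies
\begin{equation}\label{base}
|B(8r)_X|\le n^{300\xi K}\quad\text{with probability at least }0.99.
\end{equation}

\emph{Step 2: many commutators.} Put $w=\beta K$. Take random sets $Z_0\subseteq W\subseteq X$ of sizes $\theta w/2$, $w$ and $K+\theta w/2$. Since $w!\ge n^{\theta w}$, the pair $(s|_{X\setminus W},sW)$ takes at most $n^{K-\theta w/2}$ values. So $n^{\theta w/2}$ elements of $B(2r)$ fix $X\setminus W$ pointwise and preserve $W$. By \eqref{base} one of them, say $a$, moves at least $\theta w/3$ points of $W$.

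Given $X$ and the set $sX$, the bijection $s|_X$ has entropy at least $|X|\log_n|X|-w$, by \eqref{sharp}. By Shearer's inequality $s|_W$ has conditional entropy at least $w\log_n|X|-\beta w$. Revealing the set $sW$ costs only $o(w)$. So for $99\%$ of the pairs $(X,W)$ there are $|X|^wn^{-200\beta w}$ elements $s$ with the same sets $sX$ and $sW$, and with distinct restrictions to $W$.

There are $\theta w/9$ disjoint pairs $\{x,ax\}$ in $W$. With probability $1-o(1)$, at least $\theta^3w/40$ of them lie in $Z_0$. Let $Z$ consist of their first members. Sort the elements $s$ above by their restrictions to $W\setminus Z$. This gives $|X|^{|Z|}n^{-200\beta w}\ge n^{\theta^4w/50}$ elements $b\in B(2r)$ which preserve $X\setminus W$ and $Z$, fix $W\setminus Z$ pointwise, and are distinct on $Z$.

The commutator $aba^{-1}b^{-1}\in B(8r)$ fixes $X\setminus Z_0$ pointwise and equals $b^{-1}$ on $Z$. As $X\setminus Z_0$ is a random $K$-set and $\xi$ is small, this contradicts \eqref{base}.
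\end{proof}

Apply the theorem $O_\kappa(\log n)$ times. The standing assumption must fail by then, and Theorem \ref{bbs} gives the following.

\begin{cor}\label{finish}
If $|B(r)|\ge\exp(n^\kappa)$, then $\diam(G,S)\le rn^{O_\kappa(1)}$.
\end{cor}

\chapter{Main results}\label{c:main}

\section{From slow growth to large stabilizers}

Choose a small absolute constant $\sigma$ and put $\gamma=\sigma/10$. Then choose a much smaller $\kappa<\kappa_0$, and finally a large $C\ge1/\kappa$. In this section we assume that
\begin{gather}
\diam(\Alt(d)),\ \diam(\Sym(d))\le d^C\quad\text{for all }2\le d<n,\label{ind}\\
|B(n^{(1-\gamma/2)C})|<\exp(n^\kappa).\label{small}
\end{gather}
We derive a contradiction for all $n$ beyond a threshold that does not depend on $C$.

Call a length \emph{short} if it is $n^{O(\kappa C)}$, with an implied constant independent of $\kappa$ and $C$. Call a subgroup \emph{accessible} if it is generated by short elements. The statements below are nested a bounded number of times, so for small $\kappa$ all short lengths are below $n^{\gamma C/4}$. By Proposition \ref{dense},
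\begin{equation}\label{few}
\text{a short element }u\ne1\text{ fixes fewer than }n^{0.999}\text{ points.}
\end{equation}
So if $u$ is short and has order greater than $n$, then all but $n^{0.9995}$ points lie in its cycles of length greater than $n^{0.0005}\ge n^\gamma$.

A \emph{big factor} is a composition factor $\Alt(d)$ with $d>n^{1-\gamma}$.

\begin{lem}\label{access}
Let $L$ be accessible.
\begin{enumerate}
\item Every alternating composition factor of $L$ is big or has degree at most $n^\kappa$.
\item If $L$ has a big factor, then it contains a short element of order greater than $n^{10}$.
\item If the group $\Gamma$ induced by $L$ on an orbit has no big factor, then every element of $\Gamma$ is induced by a short element of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\Alt(d)^k$ is a chief factor, with $d\ge7$. The stabilizer of one of its $k\le n$ simple factors is accessible by Schreier's lemma, and it maps onto $\Alt(d)$ or $\Sym(d)$. If $d\le n^{1-\gamma}$, then \eqref{ind} and \eqref{small} give $d!/2<\exp(n^\kappa)$. This proves (1).

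If $d>n^{1-\gamma}$, apply Proposition \ref{order} in degree $d$. In its second alternative the quotient has degree between $\log^3d$ and $n^\kappa$, by (1). So it has an element of order greater than $n^{10}$, which is short by \eqref{ind}. This proves (2).

For (3) we first show that $e(\Gamma)\le n^5$. Take a maximal chain of block systems, with primitive components $P_i$ of degrees $n_i$. Refine the chain of kernels by chief series of the $P_i$, and intersect it with $N\trianglelefteq\Gamma$. Each resulting factor of $N$ is trivial or a subdirect power of a chief factor of some $P_i$. So it is perfect, or elementary abelian with the exponent of that chief factor. By Theorem \ref{emst} the exponent of $N/[N,N]$ is at most $\prod n_i^5$.

By (1), \eqref{ind} and Corollary \ref{lie}, Theorem \ref{emst} applies with $\theta=C$ and $D=n^{O(\kappa C)}$. So every quotient of $\Gamma$ of order at most $\exp(n^{3\kappa})$ has short diameter. By \eqref{small}, its order is then less than $\exp(n^\kappa)$.

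Suppose $\Gamma$ itself is not such a quotient. Take the first larger quotient along a chief series, and let $T^k$ be its bottom factor. By Schreier's lemma $T^k$ is generated by images of short elements. Since $\log|T|\le n^\kappa\log n$, we have $k>2n^\kappa$. By Theorem \ref{emst} the quotient $T^{\lceil2n^\kappa\rceil}$ has short diameter, contrary to \eqref{small}.
\end{proof}

\begin{lem}\label{good}
Let $0<\eps\le10^{-3}$ be a constant and let $\ell$ be short. Then there is a short $\ell$-smooth radius $r\ge\ell$, with $K\ge\log n$, such that
\[|B(10^4r)|\le n^{(1+\eps)K},\qquad|B(10r)_\Phi|\le n^{5\eps K}\ \text{ whenever }|\Phi|\ge n^\gamma.\]
\end{lem}

\begin{proof}
Let $T=T(r)$ be the largest number for which $B(r)$ is $T$-mixing. Then $T\le1.1K\le n^\kappa$, and by Proposition \ref{logmix} we may start with $T\ge2\log n$. Run through $\ell$-smooth radii, each a large bounded multiple of the previous one. If the first inequality fails, $K$ grows by a factor $1+\eps$. If only the second fails, $T$ grows by a factor $1+c$, by Lemma \ref{boost} and \eqref{few}. This can happen only $O(\log n)$ times.
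\end{proof}

By \eqref{os}, Lemma \ref{gain} applies at such a radius to any $u\in B(\ell)$ of order greater than $n$.

We also need a remark on powers. Let $j$ be fixed, and let a permutation of a set $O\subseteq\Om$ have order greater than $n^{j+1}$. Some power of it has order in $(n^{j+1},n^{j+2}]$, and so has $n^{o(1)}$ different cycle lengths. Raising it to the most popular length, we get
\begin{equation}\label{power}
\text{a power of order greater than }n^j\text{ that fixes }|O|n^{-o(1)}\text{ points of }O.
\end{equation}

\begin{prop}\label{pair}
Some accessible group fixes $n^\sigma$ points and has a big factor.
\end{prop}

\begin{proof}
\emph{Step 1: it suffices to find a short $u$ of order greater than $n^2$ with $n^{1/2+\sigma}$ fixed points.} Indeed, two random conjugates of $u$ have about $n^{2\sigma}$ or more fixed points in common. By Lemma \ref{explore}, with $j=2$ and $k$ a large constant, they generate a group with an orbit $O$ of size at least $n^{0.9995}$. By \eqref{few} each has order greater than $n$ on $O$. If there were no big factor, then \eqref{power} and Lemma \ref{access}(3) would contradict \eqref{few}.

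\emph{Step 2: a cycle that is cheap to learn.} Apply Lemma \ref{access}(2) to $G$, and take a short $c$ of order greater than $n^{10}$. Let $\Phi$ be a longest cycle of $c$, of length $l$, and put $u=c^l$. By Step 1 we may assume, for both $c$ and $u$, that the cycles of any one length cover at most $n^{1/2+\sigma}$ points. In particular $l\ge n^{1/2-\sigma}$.

Apply Lemmas \ref{good} and \ref{gain} to $u$ and $\Phi$, with $\xi=\sigma^2/4$. Choose $\ell$ so that $B(\ell)$ contains the first $n^2$ powers of $c$ and the random translations used below. The law of $(y,vy)$ is then invariant under $c$, up to $O(n^{-8})$.

Let $\mathcal R$ be the set of points whose cycle length $l'$ under $c$ has $l/\gcd(l,l')\le n^\sigma$. There are at most $n^{2\sigma}$ such lengths, so $|\mathcal R|\le n^{1/2+3\sigma}$. If $vy\notin\mathcal R$, then a power of $c$ fixes $vy$ and has cycles longer than $n^\sigma$ on $\Phi$. So $\Pr(vy\notin\mathcal R)\le\xi/\sigma+o(1)$. Since $\HH(vy\mid y)=\HH(vy)-\HH(y)+\HH(y\mid vy)$, we get
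\begin{equation}\label{cheap}
\HH(sy\mid X,y,s|_X)\le5\sigma .
\end{equation}
Here $y$ and the $m\le K/50$ points of $X$ are random in $\Phi$. By smoothness, the same holds up to $o(1)$ for $a\Phi$ with $a\in B(\ell)$.

\emph{Step 3: a pair with a large orbit.} Suppose that for some $a\in B(\ell)$, some $t\in B(2r)$ fixes $n^{1/4}$ points of $a\Phi$, and $\gen{aua^{-1},t}$ has an orbit $O$ with $|O|>n^{1/2+2\sigma}$. If this group has a big factor we are done. If $aua^{-1}$ has order at most $n^3$ on $O$, then a power of it is as required in Step 1. Otherwise \eqref{power} and Lemma \ref{access}(3) give such an element. So we may assume that there is no such pair $(a,t)$.

\emph{Step 4: guessing $s$.} We show that under this assumption $sx$ can be guessed, for a random $x\in\Om$, from the values of $s$ at $4m$ points. Call a probability \emph{fair} if it is at least $n^{-O(\sigma)}$.

Take random translations $a_1,a_2$ and put $u_i=a_iua_i^{-1}$. Resample $s$ given its values at $m$ random points of each $a_i\Phi$, getting $s_0$. Put $t=s_0^{-1}s$. Let $\mathcal E$ be the event that $t$ fixes $n^{1/4}$ points of each $a_i\Phi$, and that every cycle of $u_1$ meets every cycle of $u_2$ in at most $n^{3\sigma}$ points. By \eqref{cheap}, the images of two random points, one in each $a_i\Phi$, have joint conditional entropy $O(\sigma)$. So by Markov's inequality $\mathcal E$ has fair probability for $90\%$ of the $s$.

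Call $x$ and $x'$ \emph{$i$-equivalent} if they share a cycle of $u_i$, and so do $tx$ and $tx'$. All but $n^{1-\sigma}$ points lie in cycles of $u_i$ of length at least $n^{1/2-2\sigma}$. There are at most $n^{1/2+2\sigma}$ such cycles. On $\mathcal E$, by Step 3, the $t$-image of each meets at most $n^{4\sigma}$ of them. So all but $o(n)$ points have $i$-classes of size at least $n^{1/2-7\sigma}$.

Take further random translations $b_1,b_2$. Resample $s$ given its values at $m$ random points of $b_i\Phi$, getting $s_i$. By \eqref{cheap} and Markov's inequality, for $90\%$ of the $s$, at least $98\%$ of the points $x'$ are \emph{good}, in the sense that
\[\Pr(x'\in b_i\Phi\text{ and }s_ix'=sx'\mid s)\ge n^{-1/2-O(\sigma)}.\]

Given $x$, choose $x_i$ at random among the points of $b_i\Phi$ on the $u_i$-cycle of $x$. With overwhelming probability there are at most $n^{3\sigma}$ of them. Let $s$ have both typical properties above, and let $\mathcal E$ hold. Then half of the points $x$ have $n^{1/2-7\sigma}/2$ good points in each of their two classes. For these $x$, with fair probability, $x_i$ is $i$-equivalent to $x$ and $s_ix_i=sx_i$ for both $i$. In that case $tx$ lies on the $u_i$-cycle of $s_0^{-1}s_ix_i$ for both $i$. This leaves $n^{3\sigma}$ candidates for $sx=s_0tx$.

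So a guess made from the revealed values alone is right with fair probability. Let $s^*$ resample $s$ given all of them. By Cauchy--Schwarz, $\E\fix(s^{-1}s^*)\ge n^{1-O(\sigma)}$. But $\Pr(s^*=s)\le n^{4m-K}\le1/n$. For small $\sigma$ this contradicts \eqref{few}.
\end{proof}

\begin{prop}\label{feworbits}
Some accessible group $H$ fixes $n^\sigma$ points, has a big factor, and has all its non-trivial orbits of size greater than $n^{1-\gamma}$.
\end{prop}

\begin{proof}
Take $L$ from Proposition \ref{pair}. For each orbit on which $L$ has no big factor, the kernel is accessible, by Lemma \ref{access}(3) and Schreier's lemma. Let $H$ be a balanced iterated commutator of these kernels.

The commutator of two normal subgroups is the normal closure of the commutators of their generators. Chains of subgroups have length less than $n^2$, so conjugation by words of length $n^2$ in the generators of $L$ suffices. There are $O(\log n)$ levels, so $H$ is accessible.

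The group $H$ is trivial on the orbits just considered. The quotient $L/H$ has no big factor, because $(M\cap M')/[M,M']$ is abelian for normal $M$ and $M'$. So $H$ has a big factor on every other orbit of $L$. There its orbits have equal size, which must exceed $n^{1-\gamma}$.
\end{proof}

\begin{prop}\label{contra}
The assumptions \eqref{ind} and \eqref{small} are contradictory.
\end{prop}

\begin{proof}
Take $H$ as above and put $\Phi=\Fix(H)$. By Lemma \ref{access}(2), $H$ contains a short $u$ of order greater than $n$. Apply Lemmas \ref{good} and \ref{gain} to $u$ and $\Phi$, with $\xi=10^{-7}\sigma$. Choose $\ell\ge|u|$ so that $B(\ell)$ carries a random element of $H$ that is nearly uniform on each orbit.

By equivariance, the law of $vy$ given $y$ is constant on $H$-orbits, up to $O(n^{-10})$. There are at most $n^\gamma$ orbits outside $\Phi$. So on the event $vy\notin\Phi$, the point $vy$ tells at most $\gamma$ about $y$, and
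\[\xi\ge\HH(y\mid vy)\ge(\sigma-\gamma)\Pr(vy\notin\Phi)-o(1).\]
Hence we can choose $N\subseteq\Phi$ of size $n^{\sigma/2}$ such that $\Pr(vy\notin\Phi)\le10^{-6}$ for every $y\in N$. Put $M=\{y\in N:vy\notin\Phi\}$.

Take $2^{10}$ values $v_i$ of $v$, with their sets $M_i$, and independent random $a_i\in H\cap B(\ell)$. The product $\prod v_i^{-1}a_iv_i\in B(10^4r)$ fixes $N\setminus\bigcup M_i$. It fixes a point of $\bigcup M_i$ with probability at most $2n^{\gamma-1}$, as one sees by varying the first factor that can move it. So for some choice of the $a_i$, the set of points of $N$ that it moves is exactly $\bigcup M_i$. Hence the union takes at most $n^{(1+\eps)K}$ values. Ten applications of Theorem \ref{gilmer} give
\[\HH(M)\le1.26^{-10}(1+\eps)K\le0.11K.\]

Since $\HH(v)\ge0.9K$, some value $M_0$ with $|M_0|\le|N|/2$ is taken by $n^{K/2}$ elements $v$. For each of them, $v^{-1}uv\in B(5r)$ fixes the set $N\setminus M_0$, which has more than $n^\gamma$ points. By Lemma \ref{good} and \eqref{os},
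\[n^{K/2}\le|B(5r)_{N\setminus M_0}|\cdot|C_{B(4r)}(u)|\le n^{10\eps K+1},\]
which is false.
\end{proof}

\section{Conclusions}\label{s:concl}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$. A large $C$ covers all $n$ below the threshold of the last section. For larger $n$, \eqref{ind} holds, so by Proposition \ref{contra} the inequality \eqref{small} fails. By Corollary \ref{finish},
\[\diam(G,S)\le n^{(1-\gamma/2)C+O_\kappa(1)}\le n^C,\]
provided that $C$ is large in terms of $\gamma$ and $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{main} and Corollary \ref{lie}, every non-abelian finite simple group has $\diam(T)\le\mu(T)^{O(1)}$. So Theorem \ref{emst} gives $\diam(G)\le n^{O(1)}$ for transitive $G$. Finally, $\diam^+(G,S)\ll\diam(G)\log^2|G|$ by \cite[Corollary 2.3]{Ba06}.
\end{proof}

\chapter{Further conjectures and questions}\label{c:quest}

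\section{The exponent}

A transposition and an $n$-cycle give diameter of order $n^2$, and no generating set is known to give more. The exponent produced by our argument is very large.

\begin{quest}
Is $\diam(\Sym(n))\le n^{2+o(1)}$?
\end{quest}

\section{Classical groups}

Babai's conjecture now remains open only for the classical groups of unbounded rank. Lemmas \ref{couple} and \ref{gain} make sense for any group action. The rest of our proof needs an action whose degree is polynomial in $\log|G|$.

\begin{quest}
Is there a version of Lemma \ref{boost} for $\SL_n(\mathbb F_2)$, with subspaces in place of sets?
\end{quest}

\end{document}
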